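\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[text={6in,8in},centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\p{\partial}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}
\def\E{\mathcal E}
\def\A{\mathcal A}
\def\Q{\mathcal Q}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\newcommand{\pair}[1]{\langle #1\rangle}

\title[Inverse problems for hyperbolic systems]{Inverse problems for genuinely non-linear hyperbolic systems and anisotropic elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study general quasi-linear symmetric hyperbolic systems in three or more space dimensions. Small sources are placed near one world line, and the solution is recorded near another. We prove that if the fastest characteristic speed is simple and genuinely non-linear, then these data determine the topology, the differentiable structure and the causal cones of the causal diamond between the world lines. The cones need not be quadratic, and nothing is assumed about the slower modes or about conjugate and cut points. For non-linear elastodynamics we deduce that all 21 components of a generic density-normalized stiffness tensor field are uniquely determined, with no gauge. In the St.~Venant--Kirchhoff model the density is determined as well.
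\end{abstract}
\maketitle

\section{Introduction}

Let $M_0$ be a connected smooth manifold without boundary, of dimension $n\geq3$, and write $x=(t,x')$ for the points of $M=\R\times M_0$. We consider the system
\begin{equation}\label{sys}
\E(u):=\sum_{a=0}^nA^a(x,u)\,\p_au+B(x,u)=f,\qquad u=0\ \text{ for $t\ll0$},
\end{equation}
where $u$ takes values in $\R^N$. The coefficients are smooth, $(A^a)$ is a vector field with values in the real symmetric matrices, $A^0$ is positive definite, and $B(x,0)=0$. The last condition means that $u$ is the deviation from a background solution.

The equations of gas dynamics, magnetohydrodynamics and elastodynamics have this form. In general their wave fronts are not the light cones of any metric. Several families of waves coexist, and the slower ones may change multiplicity. We ask whether the geometry of such a medium is determined by sources in a set $\Omega_\inn$ and measurements in a separate set $\Omega_\out$. This {\em remote sensing} problem was solved in \cite{FLO} for two scalar model equations on a Lorentzian manifold. Here we solve it for \eqref{sys}, assuming that the fastest wave satisfies Lax's condition of genuine non-linearity. We then use the answer to prove uniqueness for fully anisotropic elastic media.

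\subsection{The general model}
For $\zeta\in T_x^*M$ write $A(\zeta)=\sum_aA^a(x,0)\zeta_a$. Let $\Gamma_x$ be the open convex cone on which $A(\zeta)$ is positive definite, and let $\Sigma_x=\p\Gamma_x\setminus0$. This is the characteristic sheet of the fastest waves. We assume:
\begin{itemize}
\item[(A1)] $N\geq2$, and $\ker A(\zeta)$ is one-dimensional for every $\zeta\in\Sigma$.
\end{itemize}
We let $r=r(\zeta)$ span this kernel, with $\pair{A(dt)r,r}=1$. The {\em causal cone} at $x$ is
$$\mathcal C_x=\{v\in T_xM:\ \zeta(v)\geq0\text{ for all }\zeta\in\Gamma_x\}.$$
A curve is {\em causal} if its velocity lies in $\mathcal C\setminus0$, and {\em time-like} if it lies in the interior of $\mathcal C$. The relations $\le$, $\ll$ and the sets $J^\pm$, $I^\pm$ are then defined as in Lorentzian geometry. Our substitute for global hyperbolicity is:
\begin{itemize}
\item[(A2)] $J^\pm(K)\cap\{|t|\leq T\}$ is compact for all compact $K\subset M$ and all $T>0$.
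\end{itemize}
This holds, for example, if $M_0=\R^n$ and the characteristic speeds are bounded.

Let $A'(z,\zeta)$ and $A''(z,\tilde z,\zeta)$ be the first and second derivatives of $\sum_aA^a(x,u)\zeta_a$ at $u=0$ in the directions $z,\tilde z\in\R^N$. Up to sign,
$$\beta(x,\zeta)=\pair{A'(r,\zeta)r,r},\qquad\zeta\in\Sigma_x,$$
is the derivative of the fastest speed along its own polarization. Genuine non-linearity \cite{Lax} means that $\beta\neq0$. We need only a weak form of it:
\begin{itemize}
\item[(A3)] For each $x$ in a dense subset of $M$ there is $\zeta\in\Sigma_x$ with $\beta(x,\zeta)\neq0$.
\end{itemize}
Conditions (A1) and (A3) hold for a polytropic gas, around any smooth flow without vacuum. They also hold for the ideal magnetohydrodynamics of such a gas when the sound speed exceeds the Alfv\'en speed.

\subsection{The elastic model}
Our main example is the equation
\begin{equation}\label{elast}
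\varrho(x')\,\p_t^2\mathbf u-\operatorname{div}\big(\p_HW(x',\nabla\mathbf u)\big)=f\qquad\text{on }\R\times\R^3.
\end{equation}
The density $\varrho>0$ and the stored energy $W$ are smooth, and
$$W(x',H)=\tfrac12\mathbf C_{ijkl}(x')H_{ij}H_{kl}+O(|H|^3),$$
with summation over repeated indices. The stiffness tensor satisfies $\mathbf C_{ijkl}=\mathbf C_{jikl}=\mathbf C_{klij}$ and is positive definite on symmetric matrices. It has 21 independent components. We assume that $\mathbf c=\mathbf C/\varrho$ is bounded. Let $\omega(x',\xi)^2$, with $\omega\geq0$, be the largest eigenvalue of the Christoffel matrix $G_{ik}(\xi)=\mathbf c_{ijkl}\xi_j\xi_l$, and let $a$ be a unit eigenvector. We assume:
\begin{itemize}
\item[(E1)] This eigenvalue is simple for all $x'$ and all $\xi\neq0$.
\item[(E2)] For each $x'$ in a dense set there is $\xi\neq0$ such that the third derivative of $W(x',\cdot)$ at $0$ in the direction $a\otimes\xi$ is non-zero.
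\end{itemize}
Condition (E1) says that the quasi-pressure wave is faster than the quasi-shear waves. The {\em St.~Venant--Kirchhoff model} is $W=\frac12\mathbf C(E,E)$, where $E=\frac12(H+H^T+H^TH)$. For this model (E2) follows from (E1). Indeed, the third derivative equals $3\varrho\,\omega^2\,a\cdot\xi$, and $a\cdot\xi$ cannot vanish identically because $S^2$ carries no tangent line field.

\subsection{Source-to-solution map and the remote sensing problem}
Let $\mu_\inn,\mu_\out:[0,1]\to M$ be smooth time-like paths such that
\begin{equation}\label{paths}
\mu_\inn(0)\not\le\mu_\out(0),\qquad\mu_\inn(1)\not\le\mu_\out(1).
\end{equation}
Let $\Omega_\inn$ and $\Omega_\out$ be arbitrarily thin, relatively compact open neighborhoods of these paths. They may be disjoint. We drive and observe only the first $m\leq N$ components of the system, and write $\Pi$ for the projection onto $\R^m\subset\R^N$. These components must couple to the fastest wave:
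\begin{itemize}
\item[(A4)] $\Pi r(\zeta)\neq0$ for all $\zeta\in\Sigma$ over $\Omega_\inn\cup\Omega_\out$.
\end{itemize}
In the examples above one can take the velocity components, so that the sources are body forces. The source-to-solution map is
$$\mathscr Lf=\Pi u|_{\Omega_\out},\qquad f\in C_c^\infty(\Omega_\inn;\R^m)\text{ small}.$$
The region to be recovered is the causal diamond
$$\D=I^+(\mu_\inn(0))\cap I^-(\mu_\out(1)).$$

\subsection{Main results}
We compare two systems, labelled by $i=1,2$. We say that they have {\em the same source and receiver regions} if there are diffeomorphisms $\Psi^k:\Omega_k^{(1)}\to\Omega_k^{(2)}$, $k\in\{\inn,\out\}$, that map $\mu_k^{(1)}$ to $\mu_k^{(2)}$ and causal cones onto causal cones. We use these maps to identify the regions.

\begin{theorem}\label{t1}
Let $n\geq3$. Consider two systems \eqref{sys}, on manifolds $M^{(1)}$ and $M^{(2)}$, that satisfy (A1)--(A4) and \eqref{paths} and have the same source and receiver regions. Suppose that $\mathscr L^{(1)}f=\mathscr L^{(2)}f$ for all sufficiently small $f$. Then there is a diffeomorphism $\Psi:\D^{(1)}\to\D^{(2)}$ such that
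\begin{equation}\label{concl}
d\Psi\big(\mathcal C^{(1)}_x\big)=\mathcal C^{(2)}_{\Psi(x)}\quad\text{for all }x\in\D^{(1)},
\end{equation}
and $\Psi=\Psi^k$ near $\mu_k^{(1)}\cap\D^{(1)}$ for $k\in\{\inn,\out\}$.
\end{theorem}

The diffeomorphism cannot be removed, since the class \eqref{sys} is invariant under changes of coordinates. For elastic media it can be removed. Fix points $x_\inn\neq x_\out$ in $\R^3$ and a time $T_0>0$, and let $\Omega_k$ be a neighborhood of $[0,T_0]\times\{x_k\}$. Let $d$ be the travel time of quasi-pressure waves, that is, the distance of the Finsler metric dual to $\omega$. Set
$$D=\{x'\in\R^3:\ d(x_\inn,x')+d(x',x_\out)<T_0\}.$$

\begin{theorem}\label{t2}
There is a proper algebraic subset $\mathcal Z$ of the space of stiffness tensors with the following property. Consider two media satisfying (E1) and (E2), whose densities and stiffness tensors agree in $\Omega_\inn\cup\Omega_\out$. Suppose that every small force supported in $\Omega_\inn$ produces the same displacement in $\Omega_\out$ in both media. Then:
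\begin{itemize}
\item[(i)] There is a diffeomorphism $\psi:D^{(1)}\to D^{(2)}$, equal to the identity near $x_\inn$, such that $\omega^{(1)}(x',d\psi^T\xi)=\omega^{(2)}(\psi(x'),\xi)$.
\item[(ii)] If $\mathbf c^{(1)}(x')\notin\mathcal Z$ for a dense set of $x'$, then $\psi$ is the identity and $\mathbf c^{(1)}=\mathbf c^{(2)}$ on $D^{(1)}=D^{(2)}$.
\item[(iii)] If, in addition, both media are of St.~Venant--Kirchhoff type, then $\varrho^{(1)}=\varrho^{(2)}$ and $\mathbf C^{(1)}=\mathbf C^{(2)}$ on this set.
\end{itemize}
\end{theorem}

\begin{remark}
The sets $D$ exhaust $\R^3$ as $T_0\to\infty$. Only one of the two media is required to be generic, and their non-linear parts need not be known in (i) and (ii). Tensors with a material symmetry belong to $\mathcal Z$, and for them we prove only (i). We do not treat reflecting boundaries. Both theorems rely on the non-linearity and make no claim about the linearized equations.
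\end{remark}

\subsection{Recovery of geometry from broken rays}
The proof of Theorem~\ref{t1} has an analytic part and a geometric part, which are linked as follows. A {\em ray} is the projection to $M$ of a bicharacteristic of $\Sigma$. We write $L\Omega$ for the set of ray directions over $\Omega\subset M$, and $\pi(v)$ for the base point of $v\in L\Omega$. The maximal ray through $v$ is $\gamma_v$, and $\gamma_v^\pm$ are its closed future and past halves.

\begin{definition}
A pair $(v,w)\in L\Omega_\inn\times L\Omega_\out$ {\em meets} if $\gamma_v^+\cap\gamma_w^-\neq\emptyset$. It is {\em simple} if this intersection is a single point, different from $\pi(v)$ and $\pi(w)$.
\end{definition}

\begin{theorem}\label{t3}
Consider two systems that satisfy (A1), (A2) and \eqref{paths} and have the same source and receiver regions. Suppose that
\begin{itemize}
\item[(S)] every pair that is simple in one of the two manifolds meets in the other.
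\end{itemize}
Then the conclusion of Theorem~\ref{t1} holds.
\end{theorem}

This theorem takes the place of the three-to-one scattering theorem of \cite{FLO}, which is specific to Lorentzian metrics. Condition (S) involves only one incoming ray. Because of this we never have to follow the slow waves that interactions create.

\subsection{Previous literature}
Kurylev, Lassas and Uhlmann \cite{KLU} discovered that non-linear interactions determine a Lorentzian conformal class from local data. Their method was extended to other scalar equations, for example in \cite{LUW,CLZ}, and to Einstein's equations in \cite{KLOU,UW}. The use of three nearly parallel incoming waves comes from \cite{CLOP}, and the use of Gaussian beams from \cite{FO}. Feizmohammadi, Lassas and Oksanen \cite{FLO} combined these tools to treat disjoint sources and receivers. We follow their scheme, and we borrow the shortcut argument in Lemma~\ref{key} from them. Recently Uhlmann, Yi and Zhai \cite{UYZ} used that framework to recover a compressible Euler flow with non-zero vorticity and no cut points. In all these works the fastest waves follow a Lorentzian metric. The same is true of the recent progress on the linear problem \cite{ORS}. For general operators of real principal type, \cite{OSSU} recovers scattering relations and ray transforms.

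For linear elastodynamics, uniqueness is known for isotropic media under simplicity or convexity conditions \cite{Rac,SUV}. There are also results for transversely isotropic media \cite{HUV} and for piecewise constant anisotropic media \cite{CNO}. The non-linear results \cite{HUW,UZ} concern isotropic media.

De Hoop, Ilmavirta, Lassas and Saksala proposed to approach general anisotropy through the Finsler geometry of the fastest wave. They recover this geometry from travel times of interior sources \cite{HILS1}, or from broken geodesics under a foliation condition \cite{HILS2}. The Riemannian broken geodesic problem was solved in \cite{KLU0}. De Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV} showed that one sheet of the slowness surface determines a generic stiffness tensor, when the Euclidean coordinates are known. Lemma~\ref{alg} removes the need to know them. Its proof uses classical ideas on symmetric determinantal surfaces, see \cite{Cat}. We know of no earlier uniqueness theorem for smooth, fully anisotropic elastic media from sources and receivers in small sets.

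\subsection{Outline of the paper}
Section~\ref{s2} collects facts on the cones and on linearization, and Section~\ref{s3} recalls Gaussian beams. In Section~\ref{s4} we show that genuine non-linearity forces almost every resonant triple of waves to interact. Section~\ref{s5} derives (S) from the data. Theorems~\ref{t3} and \ref{t1} are proved in Section~\ref{s6}, and Theorem~\ref{t2} in Section~\ref{s7}.

\section{Preliminaries}\label{s2}

\subsection{The cones}
Let $p(x,\zeta)$ be the smallest eigenvalue of $A(\zeta)$ relative to $A(dt)$. Then $\Gamma=\{p>0\}$ and $p(\zeta+h\,dt)=p(\zeta)+h$. By (A1), $p$ and $r$ are smooth near $\Sigma$ and real-analytic in $\zeta$. Moreover, $\p_{\zeta_a}p=\pair{A^a(x,0)r,r}$. In particular, the rays are parametrized by $t$.

\begin{lemma}\label{convex}
The cone $\overline\Gamma_x$ contains no line. If $\zeta\in\Sigma_x$, and $\eta$ is tangent to $\Sigma_x$ at $\zeta$ and not parallel to $\zeta$, then $\p_\zeta^2p(\eta,\eta)<0$.
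\end{lemma}
\begin{proof}
If $\pm\zeta\in\overline\Gamma_x$ and $\zeta\neq0$, then $A(\zeta)=0$, which contradicts (A1). Let $r_2,\dots,r_N$ be the other normalized eigenvectors at $\zeta$, with eigenvalues $p_l>0$. Second order perturbation theory gives
$$\p_\zeta^2p(\eta,\eta)=-2\sum_{l\geq2}\pair{A(\eta)r,r_l}^2/p_l.$$
Suppose that this vanishes. As $\pair{A(\eta)r,r}=0$, we get $A(\eta)r=0$. Thus $A(\cdot)r=0$ on the plane spanned by $\zeta$ and $\eta$. The subset of the punctured plane on which $A\geq0$ is closed. It is also open, since at its points $A$ is positive definite on $r^\perp$ by (A1). Hence it contains $-\zeta$, a contradiction.
\end{proof}

So $\Sigma_x$ and $\p\mathcal C_x\setminus0$ are cones over strongly convex analytic spheres, and $\zeta\mapsto\p_\zeta p$ identifies their directions. Also,
\begin{equation}\label{pos}
\zeta(v)>0\quad\text{if $\zeta\in\Sigma_x$, and $v\in\mathcal C_x$ is not a multiple of $\p_\zeta p$}.
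\end{equation}
The bicharacteristics, as unparametrized curves, depend only on $\Sigma$.

Such cones are the light cones of a Lorentz--Finsler metric, whose light-like geodesics are our rays. We use the following standard facts, see \cite{JS,Mi1,Mi2}.
\begin{itemize}
\item[(C1)] The relation $\le$ is closed and $\ll$ is open. If $x\le y\ll z$ or $x\ll y\le z$, then $x\ll z$.
\item[(C2)] If $x\le y$, $x\neq y$ and $x\not\ll y$, then every causal curve from $x$ to $y$ is an unbroken ray. We call such a ray {\em optimizing}.
\end{itemize}
As $t$ increases along causal curves, a causal curve between two points close to $x$ stays close to $x$.

\begin{lemma}\label{stable}
The set of pairs that meet is closed. If $(v,w)$ is simple, with intersection point $y$, then every sufficiently close pair that meets is simple. Its intersection point is close to $y$, and is the restriction of a smooth function of the pair.
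\end{lemma}
\begin{proof}
The intersections occur in a bounded time interval, and rays depend smoothly on their initial data. This gives the first claim. It also shows that the intersections of nearby pairs are close to $y$. The two rays have different velocities at $y$. Hence, in a chart, one component of the difference of their positions has non-zero $t$-derivative. The implicit function theorem finishes the proof.
\end{proof}

\subsection{Forward problem and three-fold linearization}
Fix $T$ such that $\overline\Omega_\inn\cup\overline\Omega_\out\subset\{|t|<T\}$. From now on, all estimates refer to this time interval. Let $f_1,f_2,f_3\in C_c^\infty(\Omega_\inn;\R^m)$ and $f=\sum\varepsilon_jf_j$. For small $\varepsilon$, the problem \eqref{sys} has a unique solution up to time $T$. It is smooth in $(\varepsilon,x)$ and supported in $J^+(\supp f)$, see \cite{Kato,JMR}.

Write $L$, $\E_2$ and $\E_3$ for the first three derivatives of $\E$ at $u=0$. Modulo terms without derivatives,
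$$\E_2(u,z)=A'(u,\p)z+A'(z,\p)u,\qquad\E_3(u_1,u_2,u_3)=\sum_{\rm cyc}A''(u_j,u_k,\p)u_i.$$
Here and below, the sum is over the cyclic permutations $(i,j,k)$ of $(1,2,3)$. The mixed $\varepsilon$-derivatives of $u$ at $\varepsilon=0$ are the forward solutions of
$$Lu_j=f_j,\qquad Lu_{jk}=-\E_2(u_j,u_k),\qquad Lu_{123}=-\E_3(u_1,u_2,u_3)-\sum_{\rm cyc}\E_2(u_i,u_{jk}).$$
Fix a smooth positive density on $M$. Let $f_0\in C_c^\infty(\Omega_\out;\R^m)$, and let $u_0$ be the backward solution of the transposed equation $L^tu_0=f_0$. Then $\mathscr L$ determines
\begin{equation}\label{I}
\mathcal I=\int_M\pair{f_0,u_{123}}=-\int_M\Big\langle u_0,\ \E_3(u_1,u_2,u_3)+\sum_{\rm cyc}\E_2(u_i,u_{jk})\Big\rangle.
\end{equation}
The integrands have compact support by (A2). We extend $\mathcal I$ to complex sources by multilinearity, and $\pair{\cdot,\cdot}$ always denotes the bilinear pairing.

\section{Gaussian beams}\label{s3}

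Let $\gamma$ be a ray, and let $\zeta(t)\in\Sigma$ be a bicharacteristic over it. A {\em phase} is a smooth complex function $\phi$, defined near $\gamma$, such that
$$\phi=0\ \text{ and }\ d\phi=\zeta\ \text{ on }\gamma,\qquad\operatorname{Im}\phi\geq c\operatorname{dist}(\cdot,\gamma)^2\ \text{ for some }c>0,$$
and such that $p(x,d\phi)$ vanishes to infinite order on $\gamma$. Here $p$ and $r$ are extended holomorphically in $\zeta$. Phases exist, and a phase given near one point of $\gamma$ extends along any compact segment, regardless of caustics \cite{Ral}. For bicharacteristics in $-\Sigma$ we use the phases $-\bar\phi$, and set $r(-\zeta)=r(\zeta)$.

We write $u\in\mathcal S^k(\phi)$ if $u=e^{i\lambda\phi}a+O(\lambda^{-\infty})$ as $\lambda\to\infty$, where $a\sim\sum_{l\geq0}\lambda^{k-l}a_l$. The error is measured in every $C^j$ norm.

\begin{lemma}\label{beam}
Let $b$ be smooth and supported in a small neighborhood of a point of $\gamma$. The forward solution of $Lu=e^{i\lambda\phi}b$ is in $\mathcal S^0(\phi)$. It is $O(\lambda^{-\infty})$ away from the part of $\gamma$ on which $t\geq\min_{\supp b}t$. On $\gamma$ we have $a_0=\alpha r$, where $r=r(d\phi)$, the function $\alpha$ vanishes initially, and
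\begin{equation}\label{transport}
\pair{r,L(\alpha r)}=\dot\alpha+\pair{r,Lr}\alpha=\pair{r,b}.
\end{equation}
The same statements hold, with time reversed, for $L^t$.
\end{lemma}
\begin{proof}
By complex conjugation we may assume that $\zeta\in\Sigma$. We solve
$$A(d\phi)a_0=0,\qquad iA(d\phi)a_{l+1}+La_l=\delta_{l0}b$$
to infinite order on $\gamma$. To this order, $A(d\phi)$ has kernel spanned by $r$ and range $\{z:\pair{r,z}=0\}$. So the second equation is solvable exactly when $\pair{r,La_l-\delta_{l0}b}=0$, and it then determines $a_{l+1}$ up to a term $\alpha_{l+1}r$. The solvability condition is a transport equation for $\alpha_l$. Its vector field is $\pair{r,A^a(x,0)r}\p_a$, which equals $\dot\gamma$ on $\gamma$. It therefore gives linear ordinary differential equations for the Taylor coefficients of $\alpha_l$, which we solve with zero initial data. Borel summation produces an approximate solution with error $O(\lambda^{-\infty})$. By the energy estimates it differs from $u$ by $O(\lambda^{-\infty})$.
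\end{proof}

In $\Omega_\inn$ and $\Omega_\out$ we take $b=\chi e$. Here $\chi\geq0$ is a bump function with small support, and $e\in\R^m$ satisfies $\pair{r,e}\neq0$, which is possible by (A4). Then \eqref{transport} shows that $\alpha\neq0$ once $\gamma$ has passed through $\supp b$.

\section{The three-wave interaction coefficient}\label{s4}

Fix $y\in M$ and drop it from the notation. The set of resonant quadruples is
$$\Q=\Big\{(\zeta_0,\dots,\zeta_3):\ -\zeta_0,-\zeta_1,\zeta_2,\zeta_3\in\Sigma,\ \ \sum_{j=0}^3\zeta_j=0,\ \ \zeta_2+\zeta_3\in\Gamma\Big\}.$$

\begin{lemma}\label{Q}
The set $\Q$ is a connected real-analytic manifold. If $\eta_0,\eta_1\in\Sigma$ are not parallel, then $\Q$ contains quadruples with $\zeta_0$ parallel to $\eta_0$, and with $\zeta_1,\zeta_2,\zeta_3$ arbitrarily close to parallel to $\eta_1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{convex}, the sum of two non-parallel elements of $\Sigma$ lies in $\Gamma$, and $\Sigma$ has different tangent spaces at them. So addition is an analytic submersion from the set of such pairs to $\Gamma$. The set $\Q$ is the fibre product of two copies of this submersion, and hence an analytic manifold. For $\kappa\in\Gamma$ and $\zeta\in\Sigma$ there is exactly one $s>0$ with $\kappa-s\zeta\in\Sigma$, and it depends continuously on $(\kappa,\zeta)$. Thus $\Q$ is homeomorphic to $\Gamma\times S^{n-1}\times S^{n-1}$.

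A three-dimensional subspace containing $\eta_0$ and $\eta_1$ cuts $\Sigma$ in a cone over a strictly convex closed curve. Choose $\eta_2$ and $\eta_3$ on this curve, close to $\eta_1$ and on opposite sides of it. The chords $\eta_0\eta_1$ and $\eta_2\eta_3$ cross, and this gives the required linear relation.
\end{proof}

Since $\Sigma$ is simply connected, $r$ can be chosen analytic on all of $\Sigma$. Write $r_j=r(\zeta_j)$ and $\Delta=\prod_{\rm cyc}\det A(\zeta_j+\zeta_k)$. At the points of $\Q$ where $\Delta\neq0$ we define
\begin{align}
r_{jk}&=-A(\zeta_j+\zeta_k)^{-1}\big(A'(r_j,\zeta_k)r_k+A'(r_k,\zeta_j)r_j\big),\label{rjk}\\
\A&=\sum_{\rm cyc}\big\langle r_0,\ A'(r_i,\zeta_j+\zeta_k)r_{jk}+A'(r_{jk},\zeta_i)r_i+A''(r_j,r_k,\zeta_i)r_i\big\rangle.\label{amp}
\end{align}
The coefficient $\A$ depends on the slow modes and on $A''$, about which we know nothing. However, when all four waves are nearly parallel, it has a pole whose leading coefficient involves only $\beta$. This is the Khokhlov--Zabolotskaya regime of non-linear acoustics, cf.\ \cite{Hun}.

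\begin{proposition}\label{nonzero}
Let $n\geq3$, and suppose that $\beta=\beta(y,\bar\zeta)\neq0$ for some $\bar\zeta\in\Sigma$. Then $\Delta\neq0$ and $\A\neq0$ on an open dense subset of $\Q$.
\end{proposition}
\begin{proof}
The functions $\Delta$ and $\Delta\A$ are analytic on the connected manifold $\Q$. It is therefore enough to find one point at which neither vanishes.

By Lemma~\ref{convex}, and since $n-1\geq2$, there are $e_1,e_2$ tangent to $\Sigma$ at $\bar\zeta$ such that
$$p(\bar\zeta+\theta^1e_1+\theta^2e_2+h\,dt)=h-|\theta|^2+O(|\theta|^3).$$
For small $\epsilon>0$, parametrize an affine plane by
$$\eta(\theta)=\bar\zeta+\epsilon(\theta^1e_1+\theta^2e_2)+\epsilon^2dt,\qquad\theta\in\R^2.$$
Then $p(\eta(\theta))=\epsilon^2(1-|\theta|^2+O(\epsilon))$ for bounded $\theta$. So this plane cuts $\Sigma$ in a curve that tends to the unit circle. Consider the points and weights
$$\theta_0=(1,0),\quad\theta_1=(-1,0),\quad\theta_{2},\theta_3=(\tfrac35,\pm\tfrac45),\qquad(k_0,k_1,k_2,k_3)=(-8,-2,5,5).$$
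They satisfy $\sum k_j=0$ and $\sum k_j\theta_j=0$. We can perturb the points and the weights by $o(1)$ so that these relations persist and $\eta(\theta_j)\in\Sigma$. Then the covectors $\zeta_j=k_j\eta(\theta_j)$ form a point of $\Q$.

We have $\zeta_j+\zeta_k=(k_j+k_k)\eta(\theta_{jk})$, where $\theta_{jk}=(k_j\theta_j+k_k\theta_k)/(k_j+k_k)$. In the limit,
$$\theta_{23}=(\tfrac35,0),\qquad\theta_{12},\theta_{31}=(\tfrac53,\pm\tfrac43).$$
Hence $p_{jk}=p(\eta(\theta_{jk}))$ satisfies
$$\epsilon^{-2}p_{23}\to\tfrac{16}{25},\qquad\epsilon^{-2}p_{12}\to-\tfrac{32}9,\qquad\epsilon^{-2}p_{31}\to-\tfrac{32}9.$$
The other eigenvalues of $A(\eta(\theta_{jk}))$ stay away from zero by (A1). Thus $\Delta\neq0$ for small $\epsilon$. Writing $r=r(\bar\zeta)$, we also get
$$A(\eta(\theta_{jk}))^{-1}=p_{jk}^{-1}\big(r\otimes r+o(1)\big),\qquad r_{jk}=-p_{jk}^{-1}\big(\beta r+o(1)\big).$$
We insert this in \eqref{amp}. The terms with $A''$ are bounded, and so
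$$\epsilon^2\A\ \to\ -(k_1+k_2+k_3)\,\beta^2\Big(\frac{25}{16}-\frac9{32}-\frac9{32}\Big)=-8\beta^2\neq0.\qedhere$$
\end{proof}

\section{Reduction from the source-to-solution map to broken rays}\label{s5}

Let $(\zeta_0,\dots,\zeta_3)$ be a resonant quadruple at $y$ with $\Delta\neq0$, and let $\gamma_j$ be the corresponding rays through $y$. Suppose that there are directions $v_0\in L\Omega_\out$ on $\gamma_0$ and $v_i\in L\Omega_\inn$ on $\gamma_i$, $i=1,2,3$, such that each pair $(v_i,v_0)$ is simple with intersection point $y$. Choose phases $\phi_j$ along $\gamma_j$ with $d\phi_j(y)=\zeta_j$. We take the sources
\begin{equation}\label{sources}
f_j=e^{i\lambda\phi_j}b_j,\qquad j=0,1,2,3,
\end{equation}
with $b_j$ supported very close to $\pi(v_j)$ and chosen as at the end of Section~\ref{s3}. By Lemma~\ref{beam} we have $u_j\in\mathcal S^0(\phi_j)$. The leading amplitude of $u_j$ at $y$ is $\alpha_j(y)r_j$, which is non-zero.

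\begin{proposition}\label{asym}
For the sources \eqref{sources},
$$\lim_{\lambda\to\infty}\lambda^{\frac{n-1}2}\,\mathcal I=c_y\,\A\prod_{j=0}^3\alpha_j(y),$$
where $c_y\neq0$ depends only on the density and on the phases near $y$.
\end{proposition}
\begin{proof}
We write $\int\pair{u_0,\E_2(u_i,u_{jk})}=\int\pair{Y_i,u_{jk}}$, where $Y_i=\E_2(u_i,\cdot)^tu_0$. As $(v_i,v_0)$ is simple, $Y_i$ is $O(\lambda^{-\infty})$ outside any neighborhood of $y$. Near $y$ it is in $\mathcal S^1(\phi_0+\phi_i)$. We have $\zeta_0+\zeta_i=-(\zeta_j+\zeta_k)$, so the leading amplitude of $Y_i$ at $y$ is $\sqrt{-1}\,\lambda\,\alpha_0\alpha_i\,\upsilon_i$, where
$$\pair{\upsilon_i,z}=\big\langle r_0,\ A'(r_i,\zeta_j+\zeta_k)z+A'(z,\zeta_i)r_i\big\rangle.$$
Since $\Delta\neq0$, the matrix $A(d\phi_0+d\phi_i)$ is invertible near $y$. We can therefore solve $L^tz_i=Y_i+O(\lambda^{-\infty})$ algebraically, order by order, with $z_i\in\mathcal S^0(\phi_0+\phi_i)$ supported near $y$. The leading amplitude of $z_i$ at $y$ is $\alpha_0\alpha_iA(\zeta_j+\zeta_k)^{-1}\upsilon_i$.

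By the energy estimates, $u_{jk}$ and its derivatives grow at most polynomially in $\lambda$. Hence
$$\int\pair{Y_i,u_{jk}}=\int\pair{z_i,Lu_{jk}}+O(\lambda^{-\infty})=-\int\pair{z_i,\E_2(u_j,u_k)}+O(\lambda^{-\infty}).$$
Thus any slow waves contained in $u_{jk}$ do not contribute. Now \eqref{I} becomes
$$\mathcal I=-\sqrt{-1}\,\lambda\int e^{i\lambda\Phi}\big(a+O(\lambda^{-1})\big)+O(\lambda^{-\infty}),\qquad\Phi=\sum_{j=0}^3\phi_j,$$
with an amplitude supported near $y$. By \eqref{rjk} and \eqref{amp}, $a(y)=\A\prod_j\alpha_j(y)$. We have $\Phi(y)=0$ and $d\Phi(y)=0$. The Hessian of $\operatorname{Im}\Phi$ at $y$ is positive definite, because $\gamma_0$ and $\gamma_1$ have different directions there. The claim follows from the method of stationary phase \cite[Theorem 7.7.5]{Ho}.
\end{proof}

\begin{theorem}\label{reduction}
Under the hypotheses of Theorem~\ref{t1}, condition (S) holds.
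\end{theorem}
\begin{proof}
Suppose that $(v,w)$ is simple in $M^{(1)}$ but does not meet in $M^{(2)}$. By Lemma~\ref{stable}, there are neighborhoods $\mathcal V$ of $v$ and $\mathcal W$ of $w$ with two properties. No pair in $\mathcal V\times\mathcal W$ meets in $M^{(2)}$, and every such pair that meets in $M^{(1)}$ is simple there.

By (A3), there is a point $y\in M^{(1)}$, arbitrarily close to the intersection point, at which $\beta\not\equiv0$. Lemma~\ref{Q} and Proposition~\ref{nonzero} then give a resonant quadruple at $y$ with $\Delta\neq0$ and $\A\neq0$, such that $\gamma_0$ passes through $\mathcal W$ and $\gamma_1,\gamma_2,\gamma_3$ pass through $\mathcal V$. Take the sources \eqref{sources}, and choose densities on the two manifolds that agree near $\supp b_0$. Proposition~\ref{asym} shows that $\lambda^{(n-1)/2}\mathcal I^{(1)}$ has a non-zero limit.

The sheets $\Sigma^{(1)}$ and $\Sigma^{(2)}$ agree over $\Omega_\inn$ and $\Omega_\out$. So the restriction of $\phi_j$ to a neighborhood of $\supp b_j$ extends to a phase in $M^{(2)}$, and Lemma~\ref{beam} applies there to the same sources. If the supports of the $b_j$ are small, then in $M^{(2)}$ the waves $u_0$ and $u_i$ are $O(\lambda^{-\infty})$ away from two disjoint half-rays, for each $i=1,2,3$. Every term on the right of \eqref{I} contains a product of $u_0$ with some $u_i$ or $\p u_i$. The remaining factors grow at most polynomially. Hence $\mathcal I^{(2)}=O(\lambda^{-\infty})$. This contradicts $\mathcal I^{(1)}=\mathcal I^{(2)}$. The roles of the two manifolds can be exchanged.
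\end{proof}

\section{Recovery of earliest arrivals and proofs of Theorems \ref{t3} and \ref{t1}}\label{s6}

Throughout this section we assume the hypotheses of Theorem~\ref{t3}. Apart from the labels ``in'' and ``out'', they are symmetric under time reversal.

\subsection{Departure and arrival times}
Embed $\mu_\inn=\mu_0$ and $\mu_\out=\nu_0$ in smooth foliations of thin tubes by time-like paths $\mu_a:[0,1]\to\Omega_\inn$ and $\nu_b:[0,1]\to\Omega_\out$. Here $a,b\in\R^n$ and $|a|,|b|<\delta$. By \eqref{paths} and (C1), we can take $\delta$ so small that $\mu_a(1)\not\le\mu_\out(1)$ and $\mu_\inn(0)\not\le\nu_b(0)$ in both manifolds. Define
$$f_a^-(y)=\sup\big(\{s:\mu_a(s)\le y\}\cup\{0\}\big),\qquad f_b^+(y)=\inf\big(\{s:y\le\nu_b(s)\}\cup\{1\}\big).$$
These functions are jointly continuous by (C1). We have $y\in\D$ if and only if $f_0^-(y)>0$ and $f_0^+(y)<1$. For such $y$ we have $f_a^-(y)<1$ and $f_b^+(y)>0$ for all $a$ and $b$. If $0<f_a^-(y)<1$, then $\mu_a(f_a^-(y))$ is the unique point $x$ of $\mu_a$ with $x\le y$ and $x\not\ll y$. Note also that a given ray misses $\mu_a$ and $\nu_b$ for almost all $a$ and $b$.

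We say that $y\in\D^{(1)}$ and $y'\in\D^{(2)}$ are {\em matched} if $f_a^-(y)=f_a^-(y')$ and $f_b^+(y)=f_b^+(y')$ for all $a,b$.

\begin{lemma}\label{common}
Let $y\in M^{(1)}$ and $y'\in M^{(2)}$. Suppose that $f_a^-(y)=f_a^-(y')\in(0,1)$ for all $a$ near $a_0$, and that $y,y'\notin\mu_{a_0}$. Let $v$ be the initial direction of an optimizing ray from $\mu_{a_0}$ to $y$. Then in $M^{(2)}$ the ray $\gamma_v$ is optimizing from $\pi(v)$ to $y'$.
\end{lemma}
\begin{proof}
Let $x$ be a point of the ray slightly after $\pi(v)$. Then $x\le y$ and $x\not\ll y$, so $x=\mu_a(f_a^-(y))$ for some $a$ near $a_0$. Hence $x\le y'$. As $\pi(v)\not\ll y'$, the causal curve from $\pi(v)$ through $x$ to $y'$ is an optimizing ray by (C2).
\end{proof}

\begin{lemma}\label{simple}
Let $\gamma_v$ be optimizing from $\pi(v)\in\Omega_\inn$ to $y$, and let $\gamma_w$ be optimizing from $y$ to $\pi(w)\in\Omega_\out$. Suppose that $\pi(w)\notin\gamma_v$. Move $v$ slightly forward and $w$ slightly backward along their rays, and call the results $\tilde v$ and $\tilde w$. Then $(\tilde v,\tilde w)$ is simple. Moreover, $\gamma_v$ is the only causal curve from $\pi(\tilde v)$ to $y$.
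\end{lemma}
\begin{proof}
Suppose that $q$ is a second intersection point, before $y$. The path from $\pi(v)$ to $q$ along $\gamma_v$, and then to $y$ along $\gamma_w$, is causal and broken. This contradicts (C2). An intersection point after $y$ is excluded in the same way. For the last claim, prolong a causal curve from $\pi(\tilde v)$ to $y$ back to $\pi(v)$ along $\gamma_v$, and apply (C2).
\end{proof}

The next lemma shows that a small piece of the departure times determines all the rest.

\begin{lemma}\label{key}
Let $y\in\D^{(1)}$, and let $y'\in M^{(2)}$ satisfy $f_0^-(y')>0$. Suppose that $f_a^-(y)=f_a^-(y')\in(0,1)$ for all $a$ in a non-empty open set. Then $y'\in\D^{(2)}$, and $y$ and $y'$ are matched.
\end{lemma}
\begin{proof}
Lemma~\ref{common} gives $v_1,v_2\in L\Omega_\inn$ whose rays are optimizing to $y$ in $M^{(1)}$ and to $y'$ in $M^{(2)}$. We choose $\pi(v_2)$ on a path $\mu_a$ that misses $\gamma_{v_1}$ in both manifolds. Then the two rays are distinct in both manifolds.

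Let $b$ be such that $f_b^+(y)<1$ and $\nu_b$ misses $\gamma_{v_1}$ and $\gamma_{v_2}$ in $M^{(1)}$. Let $w$ be the final direction of an optimizing ray from $y$ to $z=\nu_b(f_b^+(y))$. By Lemma~\ref{simple} and (S), in $M^{(2)}$ the half-ray $\gamma_w^-$ meets $\gamma_{v_l}$ at a point $q_l$ strictly after $\pi(v_l)$, for $l=1,2$.

Suppose that both $q_1$ and $q_2$ lie strictly before $y'$, and say that $q_1\le q_2$. Go from $\pi(v_1)$ to $q_1$ along $\gamma_{v_1}$, then to $q_2$ along $\gamma_w$, and then to $y'$ along $\gamma_{v_2}$. By (C2) this path is a single ray, so that $\gamma_{v_1}=\gamma_{v_2}$. This is a contradiction. Hence $y'\le q_l\le z$ for some $l$, and so $f_b^+(y')\leq f_b^+(y)$.

This inequality is trivial if $f_b^+(y)=1$, and by continuity it holds for all $b$. In particular, $f_0^+(y')<1$ and $y'\in\D^{(2)}$. Exchanging the manifolds gives $f_b^+(y')=f_b^+(y)$ for all $b$. These values lie in $(0,1)$ for $b$ near $0$. So the time-reversed argument gives $f_a^-(y')=f_a^-(y)$ for all $a$.
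\end{proof}

Let $y$ and $y'$ be matched. Choose $a$ and $b$ generic and close to $0$, and apply Lemma~\ref{common}, its time reversal, and Lemma~\ref{simple}. We obtain a pair $(\tilde v,\tilde w)$ that is simple in both manifolds, with intersection points $y$ and $y'$. We call it a {\em frame} for $(y,y')$. The same rays pass through any other point matched with $y$ or $y'$. Therefore each point is matched with at most one point.

\subsection{Local extension}

\begin{lemma}\label{local}
Let $y_*$ and $y_*'$ be matched. There is a diffeomorphism $\Psi$ between neighborhoods of these points such that $y$ and $\Psi(y)$ are matched for all $y$. Moreover, $d\Psi(y_*)$ maps a non-empty open subset of $\p\mathcal C^{(1)}\setminus0$ into $\pm\p\mathcal C^{(2)}$.
\end{lemma}
\begin{proof}
Let $(\tilde v,\tilde w)$ be a frame for $(y_*,y_*')$. For $y$ near $y_*$, parametrize by $\theta$, in a small ball, the rays of $M^{(1)}$ through $y$ that are close to $\gamma_{\tilde v}$. Following them back gives a smooth family $v(y,\theta)\in L\Omega_\inn$ near $\tilde v$. In the same way we define $w(y,\vartheta)\in L\Omega_\out$ near $\tilde w$. By Lemma~\ref{stable} and (S), the pair $(v(y,\theta),w(y,\vartheta))$ is simple in both manifolds. Its intersection point $q(y,\theta,\vartheta)\in M^{(2)}$ is a smooth function of all the variables.

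We claim that $q$ does not depend on $\theta$. Consider any smooth family of bicharacteristics $(x,\zeta)$ depending on $\theta$. Since $p$ is homogeneous and vanishes on them, $\zeta(\dot x)=0$, and $\zeta(\p_\theta x)$ is constant along each of them. We apply this to the family $v(y,\theta)$, with $y$ fixed. In $M^{(1)}$ all these rays pass through $y$, so $\zeta(\p_\theta x)=0$ at their base points in $\Omega_\inn$. The base points and the covectors there are the same in $M^{(2)}$. Hence $\zeta(\p_\theta q)=0$ at $q$. But $\p_\theta q$ is tangent to $\gamma_{w(y,\vartheta)}$, whose direction at $q$ differs from that of $\gamma_{v(y,\theta)}$. By \eqref{pos}, $\p_\theta q=0$.

Similarly $\p_\vartheta q=0$, and we set $\Psi(y)=q$. Thus, if a ray of $M^{(1)}$ passes through $y$ and is close to $\gamma_{\tilde v}$, then the corresponding ray of $M^{(2)}$ passes through $\Psi(y)$. The same holds for rays close to $\gamma_{\tilde w}$. This proves the statement on $d\Psi$. Exchanging the manifolds gives a smooth map with the same property. It is the inverse of $\Psi$, because a simple pair has only one intersection point.

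Let $\pi(\tilde v)\in\mu_{a_*}$. As $(a,y)\to(a_*,y_*)$, the optimizing rays from $\mu_a$ to $y$ converge to $\gamma_{\tilde v}$. This follows from compactness and the last claim of Lemma~\ref{simple}. So for $(a,y)$ near $(a_*,y_*)$, the corresponding rays of $M^{(2)}$ pass through $\Psi(y)$. Hence $f_a^-(\Psi(y))\geq f_a^-(y)$. The same argument for $\Psi^{-1}$ gives the opposite inequality. Now Lemma~\ref{key} shows that $y$ and $\Psi(y)$ are matched.
\end{proof}

\subsection{Global recovery}

\begin{proof}[Proof of Theorem~\ref{t3}]
By symmetry we may assume that $\D^{(1)}\neq\emptyset$. Any finite subset of $\D^{(1)}$ lies in the chronological future of $\mu_\inn(s)$ for small $s>0$. Hence $\D^{(1)}$ is connected and meets $\mu_\inn$. Let $Z$ be the set of points of $\D^{(1)}$ that are matched.

Let $y\in\mu_{a_0}$ be near $\mu_\inn\cap\D^{(1)}$, and let $y'=\Psi^\inn(y)$. Causal curves between points close to $y$ stay in $\Omega_\inn$, so $f_a^-(y)=f_a^-(y')$ for $a$ near $a_0$. By Lemma~\ref{key}, $y$ and $y'$ are matched. In particular, $Z\neq\emptyset$. By time reversal, the points near $\mu_\out\cap\D^{(1)}$ are matched with their images under $\Psi^\out$.

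The set $Z$ is open by Lemma~\ref{local}. It is closed in $\D^{(1)}$, since $\D^{(2)}$ is relatively compact, $f^\pm$ are continuous, and $f_0^\pm$ determine membership of $\D^{(2)}$. Hence $Z=\D^{(1)}$. By symmetry, matching is a bijection $\Psi:\D^{(1)}\to\D^{(2)}$. It is a diffeomorphism by Lemma~\ref{local}.

Fix $y\in\D^{(1)}$. The sets $d\Psi(\p\mathcal C_y^{(1)}\setminus0)$ and $\pm(\p\mathcal C^{(2)}_{\Psi(y)}\setminus0)$ are closed connected analytic hypersurfaces of the punctured tangent space. For one choice of the sign they share an open subset, and so they coincide. The sign depends continuously on $y$, and it is positive near $\mu_\inn$. This proves \eqref{concl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Combine Theorems~\ref{reduction} and \ref{t3}.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s7}

\subsection{Reduction to a symmetric system}
Let $\mu(x')>0$ be a smooth function below the least eigenvalue of $\mathbf C(x')$ on symmetric matrices. Set
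$$S_{ijkl}(x',H)=\p_{H_{ij}}\p_{H_{kl}}W+\mu\,(\delta_{ij}\delta_{kl}-\delta_{il}\delta_{jk}).$$
The added term contributes $\mu((\operatorname{tr}H)^2-|H_{\rm sym}|^2+|H_{\rm skew}|^2)$ to the quadratic form. So $S$ is positive definite on all matrices when $H$ is small. The added term also annihilates $\p_jH_{kl}$ whenever $H$ is a gradient. Hence \eqref{elast} is equivalent to the system
\begin{equation}\label{first}
\begin{aligned}
\varrho\,\p_tv_i-S_{ijkl}\,\p_jH_{kl}-(\p_{x^j}\p_{H_{ij}}W)(x',H)&=f_i,\\
S_{ijkl}\,(\p_tH_{kl}-\p_lv_k)&=0
\end{aligned}
\end{equation}
for $u=(v,H)=(\p_t\mathbf u,\nabla\mathbf u)$. This is of the form \eqref{sys}, with $m=3$.

Writing $\zeta=(\tau,\xi)$, we have $\Sigma=\{\tau=\omega(x',\xi)>0\}$, and $r$ is a multiple of $(a,a\otimes\xi/\tau)$. So (A1) follows from (E1), and (A2) and (A4) hold. The quantity $\varrho\omega^2$ is the second derivative of $W$ in the direction $a\otimes\xi$. By first order perturbation of a simple eigenvalue, $\beta$ is therefore a non-zero multiple of the third derivative in (E2). Thus (A3) holds.

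\subsection{Recovery of the Finsler metric}
We apply Theorem~\ref{t1} to the paths $s\mapsto(sT_0,x_k)$, and use vertical paths as $\mu_a$ and $\nu_b$. The projection of $\D$ to $\R^3$ is $D$. For $a$ near $0$, a small translation of $y$ in time shifts $f_a^-(y)$ by a constant. By Lemma~\ref{key}, $\Psi$ therefore commutes with such translations. Hence
$$\Psi(t,x')=(t+\varphi(x'),\psi(x')),$$
and $\psi:D^{(1)}\to D^{(2)}$ is a diffeomorphism. The transpose of $d\Psi$ maps $\overline\Gamma{}^{(2)}$ onto $\overline\Gamma{}^{(1)}$. Restricting to $\tau=1$ gives
$$\{\omega^{(1)}\leq1\}=d\varphi+d\psi^T\{\omega^{(2)}\leq1\}.$$
Both sublevel sets are compact and symmetric about the origin, so $d\varphi=0$. As $\Psi$ is the identity near $\mu_\inn\cap\D^{(1)}$, we get $\varphi=0$, and (i) follows.

\subsection{Recovery of the stiffness tensor}

\begin{lemma}\label{alg}
There is a proper algebraic subset $\mathcal Z$ of the space of stiffness tensors with the following property. Let $\mathbf c_1$ and $\mathbf c_2$ be positive definite stiffness tensors with $\mathbf c_1\notin\mathcal Z$, and let $J\in GL(3,\R)$. If $\omega_1(\xi)=\omega_2(J\xi)$ for all $\xi$, then $J$ is a multiple of an orthogonal matrix. If moreover $J=I$, then $\mathbf c_1=\mathbf c_2$.
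\end{lemma}
\begin{proof}
We encode $\mathbf c$ by the biquadratic form $Q(a,\xi)=a\cdot G(\xi)a$. The symmetries of $\mathbf c$ give $Q(a,\xi)=Q(\xi,a)$. The map $\mathbf c\mapsto Q$ is injective, since the matrices $a\otimes\xi+\xi\otimes a$ are Zariski dense in the cubic $\{\det=0\}$ and so lie on no quadric. Counting dimensions, stiffness tensors correspond bijectively to symmetric bilinear forms $\mathcal B$ on $\mathrm{Sym}^2\R^3$, through $Q(a,\xi)=\mathcal B(a\otimes a,\xi\otimes\xi)$. Set
$$\mathsf M_1=G_1(\xi)-\tau^2I,\qquad\mathsf M_2=G_2(J\xi)-\tau^2I,\qquad X=\{\det\mathsf M_1=0\}\subset\C\mathbb P^3.$$

{\em Step 1: the generic surface.} For each complex $\xi\neq0$, the linear map $\mathcal B\mapsto G(\xi)$ is onto the symmetric matrices. Also, $X$ has no points with $\xi=0$. By the algebraic version of Sard's theorem, $\mathsf M_1$ is transverse to the strata of symmetric matrices of rank $2$, $1$ and $0$, provided that $\mathbf c_1$ lies outside a proper algebraic set. We include this set in $\mathcal Z$.

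The strata have codimensions $1$, $3$ and $6$. So $\mathsf M_1$ never vanishes, $X$ is smooth where $\mathsf M_1$ has rank $2$, and the rank is $1$ at finitely many points. Near such a point, the entries of the $2\times2$ Schur complement are local coordinates $z_1,z_2,z_3$, and $\det\mathsf M_1$ is a unit times $z_1z_3-z_2^2$. Thus the partial derivatives of $\det\mathsf M_1$ generate the maximal ideal of this point.

Having finitely many critical points on $X$, the polynomial $\det\mathsf M_1$ is irreducible. It shares the root $\tau=\omega_1(\xi)$ with $\det\mathsf M_2$ for all real $\xi$, so their resultant in $\tau$ vanishes. Comparing the coefficients of $\tau^6$, we obtain $\det\mathsf M_1=\det\mathsf M_2$.

{\em Step 2: the matrices are congruent.} Let $\mathfrak I\subset\C[\tau,\xi]$ be the ideal generated by the cofactors of $\mathsf M_2$. It contains $\det\mathsf M_2$ and its partial derivatives. So each projective zero of $\mathfrak I$ is one of the singular points of Step~1, and there $\mathfrak I$ localizes to the maximal ideal. The cofactors of $\mathsf M_1$ vanish at these points. Hence they belong to $\mathfrak I$ locally at every point of $\C\mathbb P^3$.

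We use the following theorem \cite{Kutz,Joz}: a proper ideal generated by the $2\times2$ minors of a symmetric $3\times3$ polynomial matrix has codimension at most $3$, and if the codimension is $3$, then the quotient ring is Cohen--Macaulay. Thus $\C[\tau,\xi]/\mathfrak I$ is Cohen--Macaulay of dimension one, and $\mathfrak I$ is saturated. So the cofactors of $\mathsf M_1$ lie in $\mathfrak I$. All the cofactors are real forms of degree $4$. Therefore
$$\adj\mathsf M_1=\Lambda(\adj\mathsf M_2)$$
for a constant linear map $\Lambda$ of $\mathrm{Sym}^2\R^3$.

Given $a\in\C^3\setminus0$, the condition $G_1(\xi)a\in\C a$ amounts to two quadratic equations for $\xi\in\C\mathbb P^2$, and so it has a solution. Hence $a\in\ker\mathsf M_1$ at some point of $X$. For $a$ outside finitely many planes, $\mathsf M_1$ has rank $2$ at this point, and $\adj\mathsf M_1$ is a non-zero multiple of $a\otimes a$. It follows that $\Lambda$ is invertible. Since $\adj\mathsf M_2$ has rank at most one on $X$, it also follows that $\Lambda^{-1}$ preserves the matrices of rank one. Such a map is a congruence, up to sign \cite{Wat}. Dividing by the common determinant and inverting, we get $\mathsf M_2=\pm R^T\mathsf M_1R$ for some $R\in GL(3,\R)$. The coefficient of $\tau^2$ shows that the sign is $+$ and that $R$ is orthogonal. Thus
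\begin{equation}\label{QQ}
Q_2(a,J\xi)=Q_1(Ra,\xi).
\end{equation}

{\em Step 3: the symmetry of $Q_2$.} Put $P=J^{-1}R^{-1}$. By \eqref{QQ}, the symmetry of $Q_1$ and $Q_2$ gives
\begin{equation}\label{PP}
Q_1(Pa,b)=Q_1(a,Pb)\quad\text{for all }a,b\in\R^3.
\end{equation}
We show that, for generic $Q_1$, this forces $P$ to be scalar. Rescale $P$ so that $\det P=1$. We have $Q_1(P^ka,P^{-k}b)=Q_1(a,b)$ for all $k\in\mathbb Z$, and $Q_1(a,b)$ is comparable to $|a|^2|b|^2$. So the powers of $P$ are bounded, and $P$ is conjugate to a rotation, by an angle $\vartheta$ say. Such matrices form a semi-algebraic set of dimension at most $7$, since they lie in $SL(3,\R)$ and have the eigenvalue $1$.

The map induced by $P$ on $\mathrm{Sym}^2\C^3$ is diagonalizable, with eigenvalues $1$, $1$, $e^{\pm i\vartheta}$ and $e^{\pm2i\vartheta}$. If $P\neq I$, then all multiplicities $m_l$ are at most $4$. By \eqref{PP}, distinct eigenspaces are orthogonal with respect to $\mathcal B_1$. So for a fixed $P\neq I$, the solutions of \eqref{PP} form a space of dimension
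$$\sum_l\tfrac12m_l(m_l+1)\leq10+3=13.$$
The positive tensors that satisfy \eqref{PP} for some $P\neq I$ therefore lie in a semi-algebraic set of dimension at most $20<21$. We include its Zariski closure in $\mathcal Z$.

Hence $J^{-1}R^{-1}$ is scalar, which is the first claim. If $J=I$, then $R=\pm I$, and \eqref{QQ} gives $Q_2=Q_1$.
\end{proof}

We now prove (ii). By (i) and Lemma~\ref{alg}, applied with $J=(d\psi^T)^{-1}$, the differential $d\psi$ is conformal on a dense subset of $D^{(1)}$, and hence everywhere. By Liouville's theorem, $\psi$ is locally a M\"obius transformation, and so it is analytic. It is the identity near $x_\inn$, and $D^{(1)}$ is connected. Therefore $\psi$ is the identity. The second claim of Lemma~\ref{alg} and continuity now give $\mathbf c^{(1)}=\mathbf c^{(2)}$ on $D^{(1)}$.

\subsection{Recovery of the density}
In case (iii), let $\sigma=\varrho^{(2)}/\varrho^{(1)}$. By (ii), $W^{(2)}=\sigma W^{(1)}$ on $D$. Moreover, $\sigma=1$ in $\Omega_\inn\cup\Omega_\out$.

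Fix $y\in\D$ and a frame through $y$ with base points in $\D$. By Lemma~\ref{Q} and Proposition~\ref{nonzero}, there is a resonant quadruple at $y$, with rays close to those of the frame, for which $\Delta\neq0$ and $\A\neq0$. The segments of these rays between the base points lie in $\D$, where the two systems have the same cones. So Proposition~\ref{asym} applies in both media, with the same sources, the same phases along these segments, and the same constant $c_y$.

The data do not depend on the auxiliary function $\mu$, so we may take $\mu^{(2)}=\sigma\mu^{(1)}$ near the segments. There the principal coefficients $A^a(x,u)$ of the second system \eqref{first} are $\sigma$ times those of the first. Writing $\eta=d\log\sigma$, we compute
$$\sigma^{-1/2}L^{(2)}\sigma^{-1/2}=L^{(1)}+K,\qquad K(v,H)=-\tfrac12A^{(1)}(\eta)(v,H)-\big(\eta_j\mathbf C^{(1)}_{ijkl}H_{kl},\,0\big).$$
Let $r=(v,H)$ be a fast polarization. Then
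$$\pair{A^{(1)}(\eta)r,r}=-2\eta_jv_iS^{(1)}_{ijkl}H_{kl}.$$
The term with $\mu$ does not contribute here, since $H$ is a multiple of $v\otimes\xi$. Hence $\pair{Kr,r}=0$, and $K$ drops out of the transport equation \eqref{transport} and of its transposed version. So each of the four leading amplitudes at $y$ in the second medium is $\sigma(y)^{-1/2}$ times that in the first.

The quantity $\A\prod_j\alpha_j(y)$ is a multilinear form evaluated on these four amplitudes. By \eqref{rjk} and \eqref{amp}, this form is multiplied by $\sigma(y)$ in the second medium. Proposition~\ref{asym} therefore gives
$$\lim_{\lambda\to\infty}\lambda^{\frac{n-1}2}\mathcal I^{(2)}=\sigma(y)^{-1}\lim_{\lambda\to\infty}\lambda^{\frac{n-1}2}\mathcal I^{(1)}\neq0.$$
Since $\mathcal I^{(1)}=\mathcal I^{(2)}$, we conclude that $\sigma(y)=1$. This proves (iii) and completes the proof of Theorem~\ref{t2}.\qed

\end{document}
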